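\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\tpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}\noindent{\bf \thesubsection.} {\em #1. ---} }
\newcommand{\bpoint}[1]{\vspace{3mm}\par\refstepcounter{subsection}\noindent{\bf \thesubsection. #1.} }
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\Pat}{\operatorname{Pat}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fB}{\mathfrak{B}}

\begin{document}
\pagestyle{plain}
\title{Tautological relations of fixed dimension are generated in bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that for each $d$, the relations among the Graber--Vakil generators of the tautological Chow groups $R_d(\M_{g,n})$, for all $g$ and $n$, follow from finitely many of them. This confirms an expectation of Graber and Vakil. The same holds for curves of compact type, at any fixed distance from the socle. As consequences, in each dimension only finitely many relations are missing from Pixton's, the kernels of the cycle class map and of the intersection pairing are finitely generated, and the ranks of the tautological groups have a rational generating function. The proof combines Theorem~$\star$ with operators on cycles modelled on the Witt algebra.
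\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Theorem~$\star$ of Graber and Vakil \cite{gv}, in the form due to Faber and Pandharipande \cite{fp}, gives economical generators for the group $R_d(\M_{g,n})$ of tautological cycles of dimension $d$. They are decorated boundary strata in which all but at most $d$ vertices are rational and trivalent, and the other vertices come from a finite list depending only on $d$. We call them {\em small strata} (Section~\ref{small}). Graber and Vakil expected the relations among these generators to come from low genus, as they do for $d\le 1$ \cite[Sect.~5]{gv}. We prove this for every $d$.

There are two evident ways to get a new relation from an old one. At a marked point one can glue on a $3$-pointed rational curve, or a $1$-pointed nodal cubic. Any sequence of these operations and of relabelings will be called {\em attaching tails}.

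\tpoint{Theorem}\label{main}{\em For each $d$ there is an integer $N$ with the following property. For all $g$ and $n$, every relation among small strata in the Chow group $R_d(\M_{g,n})$ is, modulo the cross-ratio relation, a linear combination of relations obtained by attaching tails to relations on spaces $\M_{g',n'}$ with $g',n'\le N$.

The same is true of the groups $R^{2g-3+n-d}(\cm^{ct}_{g,n})$, with the nodal cubic replaced by a varying smooth elliptic tail.}

\medskip
No complete list of tautological relations is known, or at present even expected. The Gorenstein conjectures are false \cite{pt,cls,pixton}. Pixton's $3$-spin relations \cite{ppz} are incomplete in cohomology: there is a further relation of dimension $8$ on $\M_{2,14}$, and it is expected not to hold in Chow \cite{new}. Our proof therefore makes no attempt to find the relations. It shows that any system of relations closed under a few natural operations is finitely generated.

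The difficulty is the following. A small stratum consists of a bounded ``core'', joined up by trivalent graphs of arbitrary genus. Attaching tails can raise the genus of one of these graphs only if it carries a marked point. For $n=0$ it can do nothing at all. So there is no formal reason why new relations should not appear in every genus. We get around this in three steps.
\begin{enumerate}
\item[(A)] Add a marked point, multiply by its $\psi$-class, and attach a tail of genus $h$ there. This operator preserves dimension and relations, and it reaches every part of the curve.
\item[(B)] After enlarging the set of cores, we find a finite filtration on whose graded pieces these operators act as the vector fields $t^{h+1}\,d/dt$ act on tensor fields. The filtration is finite because of the double ramification relations.
\item[(C)] Such modules are Noetherian, even when marked points are allowed.
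\end{enumerate}

The closest earlier results concern the full homology of $\M_{g,n}$. Tosteson \cite{tosteson} proved finite generation and rationality theorems in fixed genus, and Canning, Larson, Payne and Willwacher \cite{clpw} proved finite generation as the genus varies. Arguments of this kind go back to Arbarello and Cornalba \cite{ac} and rest on Harer's vanishing theorem, which says nothing about rational equivalence. The Noetherianity of tensor products of modules of tensor fields is due to Feigin, Kanel-Belov and Khoroshkin \cite{fkk}; we include a proof of the version we need. Marked points are handled by the Gr\"obner method of Sam and Snowden \cite{ss}.

Consequences are given in Section~\ref{apps}. We emphasize what is not proved. The bound $N$ is not effective, and we do not identify the generating relations. Nor do we answer the other question raised in \cite{gv}, that of Looijenga on affine coverings.

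We work over $\mathbb C$, and Chow groups have rational coefficients.

\section{Small strata and tails}

\bpoint{Notation}
We treat the two cases of Theorem~\ref{main} together. In the {\em stable case}, put $M_{g,n}=\M_{g,n}$, and define the {\em depth} of a cycle to be its dimension. In the {\em compact type case}, put $M_{g,n}=\cm_{g,n}^{ct}$, and define the depth to be the dimension minus $g$. Depth is additive under gluing. Let $V_d(g,n)$ be the group of tautological classes of depth $d$. Markings may be indexed by any finite set.

A {\em decorated stratum} is a class $\xi_{\Gamma*}(\boxtimes_v\beta_v)$, where $\Gamma$ is a stable graph, $\xi_\Gamma$ is the gluing morphism, and each $\beta_v$ is a monomial in $\psi$- and $\kappa$-classes. These classes span the tautological ring. The pullback of a tautological class by a gluing morphism is a sum of exterior products of tautological classes \cite[App.~A]{gp}.

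\bpoint{Small strata}\label{small}
A monomial on $M_{h,m}$ is {\em small} if its degree is less than $h+\delta_{h,0}-\delta_{m,0}$. A decorated stratum is small if all its $\beta_v$ are small. By \cite[Prop.~2]{fp}, a monomial that is not small is a linear combination of decorated strata with at least one edge. By induction on the number of edges, small strata span $V_d(g,n)$.

The depth of a small monomial on $M_{h,m}$ is $m-3$ if $h=0$. If $h>0$, it is at least $2h-2+\max(m,1)$ in the stable case, and at least $h-2+\max(m,1)$ in the compact type case. So depths are nonnegative, and there are finitely many small monomials of each depth. Those of depth $0$ are called {\em trivial vertices}. They are $[M_{0,3}]$ and, in the compact type case only, $[M_{1,1}]$. Each has $2h-2+m=1$.

The {\em cross-ratio move} changes the way in which four branches are distributed between two adjacent rational trivalent vertices. It does not change the class of a stratum. Any two connected graphs built from trivial vertices, with the same genus and the same legs, are related by such moves. This is the classical fact behind the socle statements in \cite[Sect.~5]{gv}. It settles the case $d=0$, and from now on we fix $d\ge1$.

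Let $G_d(g,n)$ be the vector space with basis the small decorated graphs of depth $d$, up to isomorphism and cross-ratio moves. Theorem~\ref{main} is a statement about the kernel of the surjection $G_d(g,n)\to V_d(g,n)$.

\bpoint{Three operations}\label{ops}
Let $i$ be a marking and $j$ a new label. We use the following operations, all of which preserve depth.
\begin{itemize}
\item $a_{i,j}$ glues $M_{0,3}$ at $i$, and names the two free points $i$ and $j$.
\item $\tau_{i,h}$, for $h\ge1$, glues at $i$ a connected graph of trivial vertices with genus $h$ and one leg. The marking $i$ disappears.
\item $u_j=\psi_j\,\pi_j^*$, where $\pi_j$ forgets $j$.
\end{itemize}
The first two are defined on $G_d$ as well as on $V_d$. As $\tau_{i,h}$ is a composite of operations $a$ and $\tau_{\cdot,1}$, attaching tails means applying operations $a$, $\tau$ and relabelings.

The universal curve over a stratum is the union of the universal curves over its vertices. Hence
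\begin{equation}\label{leibniz}
u_j\,\xi_{\Gamma*}(\alpha_1\boxtimes\dots\boxtimes\alpha_r)=\sum_v \xi_{\Gamma_v*}(\alpha_1\boxtimes\dots\boxtimes u_j\alpha_v\boxtimes\dots\boxtimes\alpha_r),
\end{equation}
where $\Gamma_v$ is $\Gamma$ with the leg $j$ added at $v$. If $\alpha$ is a trivial vertex, then
\begin{equation}\label{trivial}
u_j\alpha=a_{1,j}\alpha .
\end{equation}
Indeed $\psi_j$ is a point on $\M_{0,4}$, and is the boundary divisor on $\cm^{ct}_{1,2}$.

\bpoint{A nilpotence property}\label{nu}
Let $h\ge1$. For a set $S$ of at least two markings, let $D_S$ be the divisor of curves with a rational tail carrying exactly the markings in $S$. For a marking $j\ne1$, let $\nu_j$ be the pullback to $\M_{h,n}$ of
$$\psi_j-(2h-1)D_{\{1,j\}}\in R^1(\M_{h,\{1,j\}}).$$
This divisor has degree $0$ as the point $j$ moves on a fixed smooth curve. The next lemma is thus a relative form of the nilpotence theorem of Voevodsky and Voisin \cite{voe,voi}. What matters for us is that the error term is tautological.

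\tpoint{Lemma}\label{nil}{\em A product of $4h$ distinct classes $\nu_j$ is a linear combination of decorated strata all of whose vertices have genus less than $h$.}

\begin{proof}
Such strata span an ideal $\fB$ of the tautological ring, which is preserved by forgetful pullbacks. We work modulo $\fB$. If $h=1$ then $\nu_j=\lambda_1\in\fB$, so assume $h\ge2$.

Let $K_i$ be the pullback of $\psi_i$ from $\M_{h,\{i\}}$, and let $\Delta_{ij}$ be the pullback of $D_{\{i,j\}}$ from $\M_{h,\{i,j\}}$. Then $\nu_j=K_j-(2h-2)\Delta_{1j}$. On integer combinations of symbols $K,x_1,\dots,x_n$ define a symmetric bilinear form by
$$\langle x_i,x_j\rangle=\Delta_{ij}\ \ (i\ne j),\qquad \langle x_i,x_i\rangle=-K_i,\qquad \langle x_i,K\rangle=K_i,\qquad \langle K,K\rangle=\kappa_1,$$
with $\kappa_1$ pulled back from $\M_h$. This is the Deligne pairing of divisors on the genus $h$ component.

Let $D=\sum b_ix_i-\ell K$, with $\sum b_i=\ell(2h-2)$. Pixton's twisted double ramification formula attaches to $D$ a sum of decorated strata on $\M_{h,n}$. Its part indexed by trees is the exponential of a divisor class, and this divisor is $-\frac12\langle D,D\rangle$ modulo $\fB$. The sum vanishes in the Chow ring in all degrees greater than $h$, by Clader and Janda \cite{cj}; see also \cite{bhpss}. Graphs with cycles contribute to $\fB$, so
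$$\langle D,D\rangle^{h+1}\equiv0\pmod{\fB}.$$

Put $Z=K-(2h-2)x_1$, and let $D$ be any integer combination of the $x_j-x_1$. Then
$$2\langle Z,D\rangle=\langle Z+D,Z+D\rangle-\langle Z,Z\rangle-\langle D,D\rangle,$$
so $\langle Z,D\rangle^{3h+1}\equiv0$. By polarization, any product of $3h+1$ classes $\langle Z,x_j-x_1\rangle$ vanishes. Moreover $K_1^h\equiv0$ by Section~\ref{small}. The lemma follows, since
\[\nu_j=\langle Z,x_j-x_1\rangle+(2h-1)K_1.\qedhere\]
\end{proof}

\section{Modules of tensor fields}

This section is pure algebra.

\bpoint{Tame modules}
By a {\em module} we mean a $\frac12\mathbb Z$-graded $\Q$-vector space, bounded below and with finite-dimensional pieces, together with operators $L_h$ of degree $h$ for $h\ge1$. No relations among the $L_h$ are required. Submodules are always graded. Let
$$\cH=\Q[x^{\pm1/2},\,(1-x^j)^{-1}:j\ge1].$$
A module is {\em tame} if its submodules satisfy the ascending chain condition and all have Hilbert series in $\cH$. Tameness passes to submodules, quotients, extensions and shifts of grading.

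For $\lambda,\mu\in\Q^m$, let $P(\lambda,\mu)$ be the space $\Q[t_1,\dots,t_m]$ with the operators
$$L_h=\sum_i t_i^h(\theta_i+\lambda_ih),\qquad \theta_i=t_i\partial_i+\mu_i .$$
If $s$ is a polynomial, then $[L_h,s]=D_h(s)$, where $D_h=\sum t_i^{h+1}\partial_i$.

\tpoint{Proposition (cf.\ \cite{fkk})}\label{witt}{\em The module $P=P(\lambda,\mu)$ is tame.}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial.

{\em Step 1: reductions.} Let $\ell$ be one of the linear forms $t_i$ or $t_i-t_j$. Then $\ell^aP$ is a submodule. The quotient $\ell^aP/\ell^{a+1}P$ has the form $P(\lambda',\mu')$ in $m-1$ variables. This is clear for $\ell=t_i$. For $\ell=t_i-t_j$ we have $D_h(\ell)/\ell\equiv(h+1)t_i^h$ modulo $\ell$, so the two variables merge into one with parameters $\lambda_i+\lambda_j+a$ and $\mu_i+\mu_j+a$. Put
$$\delta=\prod_it_i\prod_{i<j}(t_i-t_j)^2.$$
Then $P/\delta^bP$ embeds in a sum of modules $P/\ell^aP$, so it is tame for all $b$.

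For the same reason we may replace $P$ by $(t_1\cdots t_m)^aP$, and so assume that all $\mu_i>0$. Then each $\theta_i$ is bijective on every graded piece of $P$. Since $\theta_i\cdot t_i^h\theta_i=t_i^h(\theta_i+h)\cdot\theta_i$, conjugating by $\theta_i$ changes $\lambda_i=1$ into $\lambda_i=0$. So we may assume that $\lambda_1,\dots,\lambda_r\notin\{0,1\}$, and that $\lambda_i=0$ for $i>r$. Let
$$S=\Q[t_1,\dots,t_m]^{S_r\times S_{m-r}},\qquad W=\prod_{i>r}\theta_i .$$
The ring $S$ is Noetherian, it contains $\delta$, and it is preserved by the $D_h$. Also $P$ is a finite $S$-module.

{\em Step 2: there is a nonzero homogeneous $q\in S$ such that, for all $s\in S$, the operator $sqW$ lies in the algebra generated by the $L_h$.} Put $k=m+r$. For $f\in z_1\cdots z_k\Q[z_1,\dots,z_k]$, define $L_f$ linearly by sending $z_1^{h_1}\cdots z_k^{h_k}$ to
$$L_{h_1}\cdots L_{h_k}=\sum_{\phi}\ \prod_jt_{\phi(j)}^{h_j}\ \prod_j\Bigl(\theta_{\phi(j)}+\lambda_{\phi(j)}h_j+\sum_{l>j,\ \phi(l)=\phi(j)}h_l\Bigr).$$
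Here $\phi$ runs over all maps $\{1,\dots,k\}\to\{1,\dots,m\}$. For general $f$, read $h_j$ as the operator $z_j\,\partial/\partial z_j$ acting on $f$, and then set $z_j=t_{\phi(j)}$. At most $k$ derivatives of $f$ occur.

Divide the $z_j$ into $m$ groups, namely $r$ pairs and $m-r$ singletons. Take
$$f=s\cdot\prod_jz_j\cdot\prod_{\text{pairs }\{z,z'\}}(z-z')^2\cdot\prod_{\substack{\{z,z'\}\text{ in}\\ \text{different groups}}}(z-z')^{2k},$$
where $s$ is evaluated at one variable from each pair, followed by the singletons. The last product kills every $\phi$ that takes the same value on two different groups. So $\phi$ must be constant on each group, and must give a bijection from the groups to $\{1,\dots,m\}$.

A pair $(z,z')$ sent to $i$ contributes the operator $(\theta_i+\lambda_ih+h')(\theta_i+\lambda_ih')$. Both derivatives must fall on $(z-z')^2$, which gives the factor $2\lambda_i(1-\lambda_i)t_i^2$. This is nonzero exactly when $i\le r$. So the pairs go to $1,\dots,r$, and the singletons go to the other indices, where they contribute $W$. These $r!(m-r)!$ maps all make the same contribution. Thus $L_f=sqW$, with $q\ne0$ in $S$ independent of $s$.

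{\em Step 3: comparison with $S$-modules.} For a submodule $N\subset P$, put
$$N^\circ=\{v:Sv\subset N\},\qquad \overline N=\{v: sv\in N^\circ\text{ for some }0\ne s\in S\}.$$
Both are graded $S$-modules. Both are stable under the $L_h$, because $[L_h,s]\in S$.

By Step~2, $qW$ preserves $\overline N$. As $P/\overline N$ has no $S$-torsion, $W$ preserves $\overline N$. As $W$ is bijective on each graded piece of $P$, its inverse does too. If $v\in N$, then $qWv\in N^\circ$ by Step~2. So $Wv\in\overline N$, and hence $v\in\overline N$. We have shown that
$$N^\circ\subset N\subset\overline N.$$

The annihilator $\mathfrak a\subset S$ of $\overline N/N^\circ$ is nonzero and stable under the $D_h$. After inverting $\delta$, each $\partial_i$ is a combination of $D_1,\dots,D_m$, by the Vandermonde determinant. So $\mathfrak a$ generates a nonzero ideal of $\Q[t_1,\dots,t_m,\delta^{-1}]$ stable under all $\partial_i$, which must be the unit ideal. Clearing denominators and averaging over $S_r\times S_{m-r}$, we see that $\mathfrak a$ contains a power of $\delta$. By the Artin--Rees lemma there is a $b$, depending only on $N^\circ$, with $\overline N\cap\delta^bP\subset N^\circ$. Therefore
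\begin{equation}\label{ar}
N\cap\delta^bP=N^\circ\cap\delta^bP .
\end{equation}

Thus $N$ is an extension of a submodule of the tame module $P/\delta^bP$ by a finite $S$-module, and its Hilbert series lies in $\cH$. In an ascending chain of submodules $N_i$, the $S$-modules $N_i^\circ$ stabilize. From then on \eqref{ar} holds with a fixed $b$ and a fixed right side. The images of the $N_i$ in $P/\delta^bP$ also stabilize, so the chain does.
\end{proof}

\bpoint{Marked modules}
A {\em marked module} is a sequence of modules $M(n)$, $n\ge0$, with {\em insertion} maps $M(n)\to M(n+1)$ of degree $0$, one for each pair $1\le i<j\le n+1$. Submodules must be stable under insertions. We call $M$ tame if its submodules satisfy the ascending chain condition, and the Hilbert series $\sum\dim N(n)_e\,x^ey^n$ of each submodule $N$ is an $\cH$-linear combination of rational power series in $y$. Tameness again passes to submodules, quotients, extensions and shifts.

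Given a module $P$ and a finite alphabet $\Sigma$, define a marked module $P[\Sigma]$ by $P[\Sigma](n)=P\otimes\Q[\Sigma^n]$. The $L_h$ act on the first factor. Insertion puts a copy of the $i^{\text{th}}$ letter of a word in position $j$, shifting the later letters to the right.

\tpoint{Lemma (cf.\ \cite{ss})}\label{words}{\em If $P$ is tame, then so is $P[\Sigma]$.}

\begin{proof}
Write $w\preceq w'$ if $w'$ is obtained from $w$ by insertions. Star the first occurrence of each letter in a word. If $w$ and $w'$ use the same letters, and the starred $w$ is a subsequence of the starred $w'$, then $w\preceq w'$. So by Higman's lemma, every infinite sequence of words has an infinite subsequence that is weakly increasing for $\preceq$.

Call a family of submodules $I_w\subset P$ {\em monotone} if $I_w\subset I_{w'}$ whenever $w\preceq w'$. Monotone families satisfy the ascending chain condition. For if $I^1\subsetneq I^2\subsetneq\cdots$, choose $w_k$ with $I^k_{w_k}\ne I^{k+1}_{w_k}$. Along a weakly increasing subsequence of the $w_k$, the submodules $I^k_{w_k}$ of $P$ increase strictly, which is impossible. In particular, for each monotone family there is a finite set $\Omega$ of words such that
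\begin{equation}\label{omega}
I_w=\sum_{v\in\Omega,\ v\preceq w}I_v\qquad\text{for all }w.
\end{equation}

Order the words of each length lexicographically. Every insertion map is strictly increasing for this order. Given a submodule $N\subset P[\Sigma]$, let $I_w$ be the set of coefficients of $w$ in those elements of $N$ that involve no lexicographically larger word. This is a monotone family, and two nested submodules with the same family are equal. The ascending chain condition follows.

The Hilbert series of $N$ is $\sum_wy^{|w|}H_{I_w}(x)$. The set of words $w\succeq v_1\cdots v_l$ is the regular language
$$v_1\{v_1\}^*\,v_2\{v_1,v_2\}^*\cdots v_l\{v_1,\dots,v_l\}^*.$$
So by \eqref{omega}, $I_w$ takes finitely many values, each on a regular language. Regular languages have rational generating functions, and the lemma follows.
\end{proof}

\bpoint{Patterns}\label{patterns}
Let $X$ be a finite set of {\em legs} and $Y$ a finite set of {\em markings}. A {\em pattern} is a partition of $X\sqcup Y$ into blocks $B$, each meeting $X$, together with a genus $g_B\ge0$ for each block. We picture a block as a connected surface of genus $g_B$ with boundary circles labeled by $B$. Patterns are glued by gluing these surfaces. The {\em degree} of a pattern is $\sum_B(g_B-1+\frac12|B\cap X|)$. Write $t_B^hp$ for the pattern $p$ with $g_B$ increased by $h$.

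For distinct legs $\ell,\ell'$, let $m_{\ell\ell'}$ glue a pair of pants to $\ell$ and $\ell'$, and name its third boundary circle $\ell$. Thus $m_{\ell\ell'}$ deletes $\ell'$. It merges the blocks of $\ell$ and $\ell'$ if they differ, and adds $1$ to the genus of their block otherwise. Let $\iota_{\ell',h}$ adjoin a new block $\{\ell'\}$ of genus $h$.

Given $c\in\Q^X$ and a set $E$ of disjoint ordered pairs of legs, we define a marked module $\Pat(X,c,E)$. Its $n^{\text{th}}$ term has as basis the patterns with $Y=\{1,\dots,n\}$. Insertion puts the new marking in the block of $i$. The operators are
\begin{equation}\label{Lpat}
2L_h\,p=\sum_Bw_B\,t_B^hp+\sum_{(\ell,\ell')\in E}\iota_{\ell',h}\,m_{\ell\ell'}\,p,
\end{equation}
where
$$w_B=2g_B-2+\sum_{\ell\in B\cap X}(1+c_\ell).$$

\tpoint{Proposition}\label{pat}{\em The marked module $\Pat(X,c,E)$ is tame.}

\begin{proof}
Suppose first that $E$ is empty. Then the module is a direct sum over the partitions $\Sigma$ of $X$. The summand for $\Sigma$ is a shift of $P(0,\mu)[\Sigma]$, with one variable $t_B$ for each block, and $\mu_B=w_B/2-g_B$. It is tame by Proposition~\ref{witt} and Lemma~\ref{words}.

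Otherwise choose $(\ell,\ell')\in E$, and let $E'$ be the set of the other pairs. Let $X'=X\setminus\{\ell'\}$. Define $c'\in\Q^{X'}$ by $c'_\ell=c_\ell+c_{\ell'}$, leaving the other values unchanged. We claim that
$$m_{\ell\ell'}\colon\Pat(X,c,E)\to\Pat(X',c',E'),$$
which has degree $\frac12$, is a map of marked modules. It commutes with insertions, with the terms of \eqref{Lpat} indexed by $E'$, and with the terms for blocks containing neither $\ell$ nor $\ell'$. It carries each remaining term to a multiple of $t_C^hm_{\ell\ell'}p$, where $C$ is the block of $\ell$ in $m_{\ell\ell'}p$. The term for $(\ell,\ell')$ contributes $1$ to the coefficient. So the total is $w_B+w_{B'}+1$ if the two legs lie in different blocks $B,B'$, and $w_B+1$ if they lie in one block $B$. In both cases this equals $w_C$, computed with $c'$. The claim follows.

The term of \eqref{Lpat} for $(\ell,\ell')$ vanishes on the kernel of $m_{\ell\ell'}$. So this kernel is also a submodule of $\Pat(X,c,E')$. By induction on $|E|$, both the kernel and the image are tame.
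\end{proof}

\section{Finite generation of relations}

We prove a more general statement than Theorem~\ref{main}. Call a collection of subspaces $I(g,n)\subset V_d(g,n)$ {\em admissible} if it is preserved by relabeling and by the three operations of Section~\ref{ops}. The zero collection is admissible.

\tpoint{Theorem}\label{general}{\em Let $I$ be admissible.
\begin{enumerate}
\item[(a)] The kernels of the maps $G_d(g,n)\to V_d(g,n)/I(g,n)$ are spanned by the elements obtained from a finite set by attaching tails.
\item[(b)] The series $\sum_{g,n}\dim\bigl(V_d(g,n)/I(g,n)\bigr)x^gy^n$ is an $\cH$-linear combination of rational power series in $y$.
\end{enumerate}}

\bpoint{Pieces and cores}
We first enlarge the list of nontrivial vertices. A {\em piece} is one of the following, of depth $e$ with $1\le e\le d$.
\begin{itemize}
\item The class $[M_{0,e+3}]$. Its {\em level} is $(0,e,0)$.
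\item The class $\beta^{(k)}=\nu_{m+1}\cdots\nu_{m+k}\,\pi^*\beta$ on $M_{h,m+k}$. Here $h,m\ge1$, $0\le k<4h$, $\beta$ is a small monomial of depth $e$ on $M_{h,m}$, and $\pi$ forgets the last $k$ points. Its level is $(h,e,-k)$.
\end{itemize}
We regard $(\beta,k)$ as part of the data, and we call the marked points of a piece its legs. There are finitely many pieces. Levels are ordered lexicographically.

A {\em core} $\sigma$ is a nonempty ordered list of pieces. Let $X_\sigma$ be the set of all their legs. A pattern $p$ on $X_\sigma\sqcup Y$ is {\em allowed} if $2g_B-2+|B|\ge0$ for all blocks, and the graph joining pieces to blocks along the legs is connected. In the compact type case this graph must also be a tree.

To an allowed pair $[\sigma,p]$ we attach a tautological class $\ev[\sigma,p]$ with markings $Y$. Replace each block $B$ by a connected graph of $2g_B-2+|B|$ trivial vertices, of genus $g_B$ and with legs $B$, and push forward by the gluing morphism. A block with $g_B=0$ and $|B|=2$ just identifies its two elements. By Section~\ref{small}, the choice of graphs does not matter. If $Y\ne\emptyset$, every tautological class of depth between $1$ and $d$ is a combination of such classes.

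\tpoint{Lemma}\label{tri}{\em Let $\alpha$ be a piece and $*$ a new marking. Modulo classes $\ev[\sigma,p]$ in which every piece of $\sigma$ has lower level than $\alpha$, we have
\begin{align*}
u_*\alpha&\equiv(2h-1)\,a_{1,*}\alpha+\sum_{\ell\ge2}a_{\ell,*}\alpha&&\text{if $\alpha$ has genus $h\ge1$,}\\
u_*\alpha&\equiv D_{\{1,2\}}+\sum_{\ell\ge3}a_{\ell,*}\alpha&&\text{if $\alpha$ has genus $0$.}
\end{align*}}

\begin{proof}
Let $\alpha=\beta^{(k)}$ have genus $h\ge1$ and depth $e$. Comparing $\psi_*$ with its pullback from $M_{h,\{1,*\}}$ gives
$$\psi_*=\nu_*+(2h-1)\sum_{S\ni1}D_S+\sum_{S\not\ni1}D_S,$$
where $S$ runs over the sets of at least two markings that contain $*$. Multiply by $\pi_*^*\alpha$, the pullback of $\alpha$ by the map forgetting $*$. The terms with $|S|=2$ are those in the statement.

The term $\nu_*$ gives $\beta^{(k+1)}$. If $k+1<4h$, this is a piece of lower level. If $k+1=4h$, it is a combination of strata with all vertices of genus less than $h$, by Lemma~\ref{nil}. This remains true after we expand them into small strata.

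Suppose $|S|\ge3$. The pullback of $\alpha$ to $D_{S\setminus\{*\}}$ is a sum $\sum\gamma'\boxtimes\gamma''$ of tautological classes, with $\gamma'$ on the genus $h$ factor. So the term for $S$ is the pushforward of $\sum\gamma'\boxtimes\pi_*^*\gamma''$. The second factor has positive depth, so $\gamma'$ has depth less than $e$. After expanding both factors into small strata, each piece has genus less than $h$ or depth less than $e$.

Now let $\alpha=[M_{0,m}]$. Then $\psi_*=\sum D_S$, summed over the sets $S$ of at least two markings with $*\in S$ and $1,2\notin S$. The terms with $|S|=2$ are the $a_{\ell,*}\alpha$ with $\ell\ge3$. The largest $S$ gives $D_{\{1,2\}}$. Every other term is glued from two genus $0$ pieces of smaller depth.
\end{proof}

The divisor $D_{\{1,2\}}$ in this lemma is not of lower level. It is glued from a trivalent vertex and another copy of $\alpha$, with legs $1',\dots,m'$, say. We record it as $\ev[\alpha,p_0]$, where $p_0$ has the genus $0$ blocks
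\begin{equation}\label{p0}
\{1',1,2\},\quad\{2',*\},\quad\{3',3\},\ \dots,\ \{m',m\}.
\end{equation}
This term is the reason for the set $E$ in Section~\ref{patterns}.

\bpoint{The formal module}
Let $F(g,Y)$ be the vector space with basis the allowed pairs $[\sigma,p]$ of depth $d$ and total genus $g$, with markings $Y$. It is finite-dimensional. We lift the operations of Section~\ref{ops} to $F$.

The operation $a_{i,j}$ adds $j$ to the block of $i$. The operation $\tau_{i,h}$ deletes $i$ and adds $h$ to the genus of its block. To lift $u_*$, fix for each piece $\alpha$ an expression for $u_*\alpha$ as in Lemma~\ref{tri}, including the terms of lower level, and using \eqref{p0}. Then set
\begin{equation}\label{uformal}
u_*[\sigma,p]=\sum_B(2g_B-2+|B|)\,[\sigma,p_{B,*}]+\sum_{\alpha\in\sigma}[\sigma,p]_\alpha .
\end{equation}
Here $p_{B,*}$ is $p$ with $*$ added to $B$. The element $[\sigma,p]_\alpha$ is obtained by substituting the fixed expression for $u_*\alpha$ in place of $\alpha$, gluing each pattern in that expression to $p$ along the legs of $\alpha$. The resulting patterns are allowed, since $2g_B-2+|B|$ is additive under gluing.

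By \eqref{leibniz} and \eqref{trivial}, $\ev$ commutes with all three operations. On $F$ we have the identities
\begin{equation}\label{comm}
\begin{aligned}
u_*a_{i,j}&=a_{i,j}u_*+a_{i,*}a_{i,j},\\
u_*\tau_{i,h}&=\tau_{i,h}u_*+(2h-1)\,\tau_{i,h}a_{i,*}.
\end{aligned}
\end{equation}
Indeed, gluing along legs commutes with gluing along markings, so the second sum in \eqref{uformal} commutes with $a_{i,j}$ and $\tau_{i,h}$. In the first sum, the coefficient of the block of $i$ increases by $1$ and by $2h-1$ respectively.

We make $F(n)=\bigoplus_gF(g,n)$ into a marked module, graded by $g$. The insertions are the operations $a_{i,*}$, followed by relabeling. The operators are
$$L_h=\tfrac12\,\tau_{*,h}\Bigl(u_*-\sum_{i=1}^na_{i,*}\Bigr).$$

\tpoint{Proposition}\label{Ftame}{\em The marked module $F$ is tame.}

\begin{proof}
Give each piece a positive integer rank, so that the rank of $\alpha$ exceeds $d$ times the rank of every piece of lower level. The rank of a core is the sum of the ranks of its pieces. A core of depth at most $d$ has at most $d$ pieces. So the terms of lower level in Lemma~\ref{tri} strictly decrease the rank of a core. Rank therefore defines a finite filtration of $F$ by marked submodules. The associated graded is a finite direct sum $\bigoplus_\sigma F_\sigma$, where $F_\sigma$ has as basis the allowed patterns for $\sigma$.

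We compute $2L_h$ on $F_\sigma$. For a leg $\ell$ of a piece $\alpha$, let $c_\ell$ be the coefficient of $a_{\ell,*}\alpha$ in Lemma~\ref{tri}. Let $E$ consist of one pair for each genus $0$ piece, namely its first two legs. The terms that simply add $*$ to a block $B$ give $t_B^hp$, with total coefficient
$$(2g_B-2+|B|)+\sum_{\ell\in B\cap X_\sigma}c_\ell-|B\cap Y|=w_B .$$
The only other terms come from \eqref{p0}. For the pair $(\ell,\ell')\in E$, gluing $p_0$ to $p$ and applying $\tau_{*,h}$ gives $\iota_{\ell',h}m_{\ell\ell'}p$. We recover \eqref{Lpat} exactly.

The genus of $[\sigma,p]$ differs from the degree of $p$ by a constant depending only on $\sigma$. So $F_\sigma$ is a shift of a submodule of $\Pat(X_\sigma,c,E)$, and Proposition~\ref{pat} applies.
\end{proof}

\bpoint{Proof of Theorem~\ref{general}}
Let $K=\ev^{-1}(I)\subset F$. It is preserved by all three operations, so it is a marked submodule.

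{\em Bounding the genus.} Let $K_N\subset K$ be spanned by the elements obtained by attaching tails to elements of $K$ of genus at most $N$. The operation $u_*$ preserves $K$ and does not change the genus. By \eqref{comm}, and induction on the number of tails attached, it preserves $K_N$. Hence $K_N$ is stable under the $L_h$, and is a marked submodule of $F$. The $K_N$ form an ascending chain with union $K$. By Proposition~\ref{Ftame}, $K=K_N$ for some $N$.

{\em Bounding the number of markings.} Consider $\bigoplus_{g\le N}F(g,\cdot)$ with its insertions, and with all $L_h$ replaced by zero. It is a submodule of a finite sum of marked modules $P[\Sigma]$, with each $P$ finite-dimensional. By Lemma~\ref{words}, its submodule $\bigoplus_{g\le N}K(g,\cdot)$ is generated under insertions by finitely many elements. So $K$ is spanned by the elements obtained from a finite set by attaching tails.

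{\em Returning to small strata.} Fix an expansion of each piece into small strata, taking a small monomial to be its own expansion. Substitution defines maps $\Phi\colon F(g,n)\to G_d(g,n)$. They commute with attaching tails and with the maps to $V_d(g,n)$.

Every small stratum lies in the image of $\Phi$, except for those consisting of one vertex with no legs. By Section~\ref{small}, these exceptions occur for only finitely many pairs $(g,0)$. For all other $(g,n)$ the map $\Phi$ is surjective, so the kernel in (a) is $\Phi(K(g,n))$. Take the images of our generators of $K$, and add bases of the kernels for the exceptional pairs. This proves (a).

Outside the exceptional pairs, $V_d/I=F/K$. So (b) follows from Proposition~\ref{Ftame}. \qed

\medskip
Theorem~\ref{main} is part (a) with $I=0$.

\section{Applications}\label{apps}

\bpoint{Homological and numerical equivalence}
Let $I^{\rm hom}\subset V_d$ be the kernel of the cycle class map. Let $I^{\rm Gor}\subset V_d$ be the {\em Gorenstein kernel}. It consists of the classes $\alpha$ with $\int\alpha\gamma=0$ for all tautological $\gamma$; in the compact type case the integral is $\int_{\M_{g,n}}\lambda_g\alpha\gamma$. The Gorenstein kernel is nonzero in general, in both cases \cite{pt,cls}.

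Both collections are admissible. For $I^{\rm hom}$, this is because the cycle class map commutes with proper pushforward, flat pullback and Chern classes. For $I^{\rm Gor}$, it follows from the projection formula, since the adjoints of the three operations preserve tautological classes. In the compact type case we also use that $\lambda_g$ is compatible with forgetting points, and restricts to $\lambda_{g-h}\boxtimes\lambda_h$ on a separating boundary divisor. Theorem~\ref{general}(a) now gives the following.

\tpoint{Corollary}{\em Theorem~\ref{main} also holds for tautological cohomology, and for the Gorenstein quotient. In each depth, all homologically trivial tautological cycles are linear combinations of cycles obtained from finitely many by attaching tails. The same is true of the Gorenstein kernel.}

\bpoint{Pixton's relations}
The $3$-spin relations are linear combinations of decorated stable graphs. They include the cross-ratio relation, and their span is closed under the tautological operations.

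\tpoint{Corollary}{\em For each $d$ there is a finite set of tautological relations with the following property. The relations obtained from it by attaching tails, together with the $3$-spin relations, span all relations among decorated strata of dimension $d$ on all $\M_{g,n}$. This holds both in Chow and in cohomology.}

\begin{proof}
Clader, Grushevsky, Janda and Zakharov \cite{cgjz} derive the boundary expressions of Section~\ref{small} from the double ramification relations. These in turn follow from the $3$-spin relations \cite{cj}. So modulo the $3$-spin relations, every relation is a relation among small strata. Apply Theorem~\ref{general}(a) with $I=0$ or $I=I^{\rm hom}$.
\end{proof}

By \cite{new}, this finite set cannot be empty for $d=8$ in cohomology.

\bpoint{Ranks of tautological groups}
A power series in $x$ that lies in $\cH$ has eventually quasi-polynomial coefficients. So Theorem~\ref{general}(b) gives:

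\tpoint{Corollary}{\em For each $d$, the series
$$\sum_{g,n}\dim R_d(\M_{g,n})\,x^gy^n\qquad\text{and}\qquad\sum_{g,n}\dim R^{2g-3+n-d}(\cm^{ct}_{g,n})\,x^gy^n$$
are rational functions. For fixed $d$ and $n$, their coefficients are quasi-polynomials in $g$ for $g\gg0$. The same is true for tautological cohomology, for the rank of the intersection pairing, and for the dimensions of $I^{\rm hom}$ and $I^{\rm Gor}$.}

\end{document}
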